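\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\title{Persisting randomness in growing Young diagrams:\\ Thoma's theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a $d$-dimensional Young diagram grow box by box, in such a way that all histories of a given diagram are equally likely. We determine the Doob-Martin boundary of these Markov chains for every $d$. A sequence of growing diagrams converges if and only if the uniform distributions on their boxes converge weakly on $(\bN_0\cup\{\infty\})^d$. The limit generates the tail $\sigma$-field, and all boundary points are minimal. For $d=2$ this is the theorem of Thoma, Vershik and Kerov. For $d\ge 3$ it shows that an analogue of the Plancherel growth process exists and is unique. We also obtain a limit shape for each boundary point. The proofs use a correlation inequality and the Brunn-Minkowski inequality in place of enumeration formulas.
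\end{abstract}

\noindent\textbf{Keywords:} Boundary theory, central measures, limit shapes, linear extensions, plane partitions.

\section{Introduction}\label{sec:intro}

Many sequential procedures build their output by occupying the elements of a partially ordered background set one at a time, where an element becomes available once everything below it is occupied. With random input the occupied sets $X_0\subset X_1\subset\cdots$ form a Markov chain. In the basic examples this chain is \emph{central}: all histories that lead to the same state have the same probability. What is still visible of the early steps after a long time is recorded by the tail $\sigma$-field $\cT(X)$. \citet{Gr15} calls this \emph{persisting randomness} and shows how to read it off from the boundary introduced by \citet{Doob59}.

Two of the examples in Gr\"ubel's paper are of this type. For the P\'olya urn the background set consists of two disjoint copies of $\bN_0$, and what persists is the proportion of the colours \citep{BK64}. For binary search trees it is the complete binary tree, and what persists is, for each node, the proportion of the occupied nodes that descend from it \citep{EGW12}. In both cases the background set is a forest. Different branches do not constrain each other, and histories are counted by a product formula.

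The natural next background set is the lattice $\bN_0^d$. For $d=2$ the states are Young diagrams, and the boundary is known through the work of \citet{Thoma64} and \citet{VK81} on the characters of the infinite symmetric group. Only the frequencies of the rows and columns persist. If all of these vanish then the chain is the Plancherel growth process, whose limit shape was found by \citet{LS77} and \citet{VK77}. For $d\ge3$, beginning with plane partitions, no hook formula, determinantal formula or connection to representation theory is available. \citet{Ver22} divided the central chains according to the dimension of the set on which they grow and showed that the ergodic ones of dimension one are determined by their frequencies. To our knowledge the general classification has remained open, and neither the existence nor the uniqueness of a Plancherel process has been established for any $d\ge 3$.

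In the present paper we solve the problem for all $d$. The answer has the same form as for search trees: what persists is, for each $z\in\bN_0^d$, the proportion of the occupied sites that lie above $z$, and nothing else (Theorem~\ref{thm:main}). These proportions determine the diagram $X_n$ up to $o(n)$ boxes (Theorem~\ref{thm:shape}).

The next section recalls the boundary theory that we need. In Section~\ref{sec:freq} we state the classification and show that frequencies are conserved in the passage to the boundary. In Section~\ref{sec:shape} we show that they determine the shape, and that the shape determines the chain. The last section contains comments on the methods and their sources.

\section{A brief summary of boundary theory for central chains}\label{sec:summ}

Let $d\ge2$ and let $\bV=\bN_0^d$ carry the coordinatewise order. An \emph{ideal} is a subset that contains, with any point, all points below it. A \emph{diagram} is a finite ideal, and its elements are its boxes. A \emph{path} is a sequence of diagrams that grows by one box in each step. We write $\dim(\lambda/\kappa)$ for the number of paths from $\kappa$ to $\lambda$, and $\dim\lambda=\dim(\lambda/\emptyset)$.

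A random infinite path $X=(X_n)_{n\in\bN_0}$ with $X_0=\emptyset$ is a \emph{central chain} if there is a function $h$ such that
\[
 P(X_1=\kappa_1,\ldots,X_m=\kappa_m)=h(\kappa_m)
\]
for all paths $\emptyset,\kappa_1,\ldots,\kappa_m$. It is then a Markov chain. If $h>0$, its Martin kernel at $(\kappa,\lambda)$ is $\dim(\lambda/\kappa)/(h(\kappa)\dim\lambda)$, so all such chains have the same Doob-Martin compactification. In it, a sequence $(\lambda^n)$ of diagrams with $\#\lambda^n\to\infty$ \emph{converges} if
\[
 \lim_{n\to\infty}\frac{\dim(\lambda^n/\kappa)}{\dim\lambda^n}\quad\text{exists for all diagrams }\kappa .
\]
Equivalently, the initial segments of a uniformly chosen path from $\emptyset$ to $\lambda^n$ converge in distribution. The limit is a central chain, and we identify the boundary point with the distribution of this chain. The boundary carries the topology of weak convergence. As there are finitely many diagrams of each size, every sequence with $\#\lambda^n\to\infty$ has a convergent subsequence.

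For any central chain and $n\ge m$,
\[
 P(X_1=\kappa_1,\ldots,X_m=\kappa_m\mid X_n,X_{n+1},\ldots)=\frac{\dim(X_n/\kappa_m)}{\dim X_n}.
\]
By reverse martingale convergence, $X_n$ tends almost surely to a boundary point $X_\infty$, and $X_\infty$ is the conditional distribution of $X$ given $\cT(X)=\bigcap_n\sigma(X_n,X_{n+1},\ldots)$. A tail event has conditional probability equal to its indicator. Hence
\begin{equation}\label{eq:tail}
 \cT(X)=_{\text{a.s.}}\sigma(X_\infty),\qquad P(X\in\,\cdot\,)=\E X_\infty(\,\cdot\,).
\end{equation}
A boundary point is \emph{minimal} if its chain has a trivial tail $\sigma$-field.

Below, `increasing' is meant in the weak sense, $|y|$ is the $\ell^1$-norm, and $\vol$ is Lebesgue measure. The letter $C$ denotes constants that depend on $d$ only.

\section{Frequencies}\label{sec:freq}

Let $\bar\bV=(\bN_0\cup\{\infty\})^d$, a countable compact space. We regard the uniform distribution $\pi(\lambda)$ on the boxes of $\lambda$ as a measure on $\bar\bV$. The indicators of the sets $\{x\in\bar\bV:\,x\ge z\}$, $z\in\bV$, are continuous and span a dense algebra of functions. So $\pi(\lambda^n)$ converges weakly if and only if
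\[
 \frac{\#(\lambda^n\cap(z+\bV))}{\#\lambda^n}\quad\text{converges for every }z\in\bV .
\]
Write $\alpha(z)$ for $\alpha(\{z\})$ and $e_1,\ldots,e_d$ for the unit vectors. Let $\Theta_d$ be the set of probability measures $\alpha$ on $\bar\bV$ with
\[
 \alpha(\bV)=0,\qquad \alpha(z+e_i)\le\alpha(z)\ \text{ whenever } z_i<\infty,
\]
endowed with the weak topology.

\begin{theorem}\label{thm:main}
\emph{(a)} A sequence of diagrams with $\#\lambda^n\to\infty$ converges in the Doob-Martin sense if and only if $\pi(\lambda^n)$ converges weakly. The Doob-Martin limit $P_\alpha$ depends only on $\alpha=\lim\pi(\lambda^n)$, and $\alpha\mapsto P_\alpha$ is a homeomorphism from $\Theta_d$ onto the boundary.

\smallbreak
\emph{(b)} Under $P_\alpha$ we have $\pi(X_n)\to\alpha$ almost surely, and $\cT(X)$ is trivial.

\smallbreak
\emph{(c)} For every central chain, $\pi(X_n)$ converges almost surely to a random element $\alpha_\infty$ of $\Theta_d$ that generates $\cT(X)$ up to null sets. Given $\alpha_\infty=\alpha$, the chain has distribution $P_\alpha$.
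\end{theorem}

\noindent\textbf{Remark } (a) For $d=2$ the set $\Theta_d$ is Thoma's simplex. For $d=3$ an element of $\Theta_d$ consists of three decreasing two-dimensional arrays for the lines parallel to the axes, three decreasing sequences for the planes parallel to the coordinate planes, and one number for the bulk, with total sum~1.

\smallbreak
(b) Let $\boldsymbol\infty=(\infty,\ldots,\infty)$. By the theorem there is exactly one central chain for which every hyperplane $\{x_i=j\}$ has frequency zero, the one with $\alpha=\delta_{\boldsymbol\infty}$. This is the $d$-dimensional \emph{Plancherel process}. It is invariant under permutations of the coordinates. It describes the beginning of a uniform linear extension of a product of $d$ chains whose lengths all tend to infinity, whatever their ratios. For example, the second element of such an extension is each of the $d$ candidates with probability tending to $1/d$.\hfill$\triangleleft$

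\bigbreak
The proof will be completed at the end of Section~\ref{sec:shape}. We work in continuous time. For a finite set $S\subset\bV$ and $t>0$, the \emph{order polytope} $\cO(S,t)$ is the set of increasing functions $f:S\to[0,t]$. With $f$ uniformly distributed on $\cO(S,t)$ we put
\[
 S[s]=\{x\in S:\ f(x)\le s\},\qquad 0\le s\le t;
\]
the horizon $t$ will be clear from the context. The polytope is a union of congruent simplices, one for each linear extension of $S$ \citep{Sta86}. Therefore the points of $S$ enter in the order of a uniform linear extension, and the set of entrance times is an independent uniform sample from $[0,t]$. In particular, $\#S[s]$ is binomial with parameters $\#S$ and $s/t$. Also, given $S[s]$, the restriction of $f$ to this set is uniform on $\cO(S[s],s)$.

\begin{lemma}\label{lem:mono}
Let $S\subset\bV$ be finite, let $I$ be an ideal, and fix the horizon $t$.

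\emph{(a)} There is a coupling with $(S\cap I)[s]\subset S[s]\cap I$ for all $s$.

\emph{(b)} There is a coupling with $S[s]\setminus I\subset (S\setminus I)[s]$ for all $s$.
\end{lemma}

\begin{proof}
Order polytopes are closed under pointwise maxima and minima. By the FKG inequality for densities \citep{KR80}, increasing functions are therefore nonnegatively correlated under the uniform distribution. The density of $f|_{S\cap I}$ at $g\in\cO(S\cap I,t)$ is proportional to the volume of the set of extensions of $g$ to an element of $\cO(S,t)$, and this volume decreases in $g$. So $f|_{S\cap I}$ is stochastically smaller than a uniform element of $\cO(S\cap I,t)$. In the same way, $f|_{S\setminus I}$ is stochastically larger than a uniform element of $\cO(S\setminus I,t)$. Stochastic order can be realized by a pointwise ordered coupling \citep{Str65}.
\end{proof}

Thus the expected share of an ideal can only decrease with time. We will show that a thin slab loses very little of its share. The reason is that the layers of a thin set are nearly independent, in the following sense. We write points of $\bV$ as $(j,x)$ with $j\in\bN_0$ and $x\in\bN_0^{d-1}$.

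\begin{lemma}\label{lem:layers}
Let $\lambda$ be a diagram with $n\ge1$ boxes, let $\ell=n^{1/d}$, and let $K$ be an integer with $1\le K\le2\ell$. Let $S=\{(j,x)\in\lambda:\,(K,x)\notin\lambda\}$, with layers $S_j=\{x:\,(j,x)\in S\}$. Then
\[
 \vol\cO(S,1)\ \ge\ \exp\bigl(-Cn(K/\ell)^{1/3}\bigr)\prod_{j<K}\vol\cO(S_j,1).
\]
\end{lemma}

\begin{proof}
Each $S_j$ is downward closed within $F=\{x:\,(K,x)\notin\lambda\}$, and $S_0\supset S_1\supset\cdots$. Given $g_j\in\cO(S_j,1)$ for $0\le j<K$, extend each $g_j$ by $+\infty$ to an increasing function on $F$. At each $x$, arrange the $K$ values in increasing order, breaking ties by the index. Order statistics are increasing functions of the sample, so the finite sorted values form an element of $\cO(S,1)$. Once the orderings at all sites are fixed, this sorting map is a permutation of the coordinates and preserves volume. We look for a large set of inputs on which few orderings occur.

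For $x\in\bN_0^{d-1}$, obtain $x^+$ by adding $1$ to the first of the largest coordinates of $x$. The steps $x\to x^+$ partition $\bN_0^{d-1}$ into half-lines parallel to the axes. Let $H$ be the number of pairs consisting of an index $j<K$ and a half-line that meets $S_j$. These pairs correspond to distinct lines of $\bV$. In each of the $d-1$ directions, at most $n/\ell$ lines contain $\ell$ or more boxes of $\lambda$. On any other line that is counted, the constant coordinates of $x$ are less than $\ell-1$, by the choice of the direction. There are at most $K\ell^{d-2}\le2n/\ell$ such lines per direction. Hence $H\le3dn/\ell$.

Let $\tau=\frac14(K/\ell)^{1/3}\le\frac12$ and take
\[
 g_j=(1-\tau)f_j+\tau U_j,
\]
where the $f_j$ are uniform on $\cO(S_j,1)$, the $U_j$ are uniform on $[0,1]$, and all are independent. An \emph{inversion} is a triple $(i,j,x)$ with $i<j$ and $x\in S_j$ such that the indices $i$ and $j$ are ordered differently at $x$ and at $x^+$. If $x^+\in S_j$, this requires $\tau(U_j-U_i)$ to lie between the values of $(1-\tau)(f_i-f_j)$ at $x$ and at $x^+$. Given the $f$'s, the probability of this is at most
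\[
 \tau^{-1}\bigl(f_i(x^+)-f_i(x)+f_j(x^+)-f_j(x)\bigr).
\]
Along a half-line these bounds sum to at most $2/\tau$, and there is at most one further site $x\in S_j$ on it. The expected number of inversions is therefore at most $3KH/\tau$.

So we can fix values of the $U_j$ for which, with probability at least $1/2$, there are at most $J=\lfloor6KH/\tau\rfloor$ inversions. The corresponding inputs $(g_j)$ form a set of volume at least $\frac12(1-\tau)^n\prod_j\vol\cO(S_j,1)$.

The ordering at $x$ is determined by the ordering at $x^+$ and an inversion table. This table has one nonnegative entry for each $j$ with $x\in S_j$, and its entries sum to the number of inversions at $x$. Outside $S_0$ the ordering is the natural one. Hence the number of families of orderings with at most $J$ inversions is at most
\[
 \binom{n+J}{J}=\sum_k\binom nk\binom Jk\le\sum_k\frac{(nJ)^k}{k!^2}\le e^{2\sqrt{nJ}} .
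\]
It follows that $\vol\cO(S,1)\ge\frac12(1-\tau)^ne^{-2\sqrt{nJ}}\prod_j\vol\cO(S_j,1)$. Since $J\le Cn(K/\ell)^{2/3}$ and $n(K/\ell)^{1/3}\ge1$, this is the assertion.
\end{proof}

\begin{lemma}\label{lem:leak}
Let $\lambda$ be a diagram and let the horizon satisfy $t\ge\#\lambda$. If all coordinates of $z\in\bV$ are at most $k$, then for $0<s\le t$,
\[
 0\ \le\ \frac st\,\#\bigl(\lambda\cap(z+\bV)\bigr)-\E\#\bigl(\lambda[s]\cap(z+\bV)\bigr)\ \le\ Ck^{1/7}s^{1-1/(7d)} .
\]
\end{lemma}

\begin{proof}
We first show that for the slab $I=\{(j,x):\,j<k\}$ and any diagram with $n$ boxes,
\begin{equation}\label{eq:half}
 \E\#(\lambda[t/2]\cap I)\ \le\ \tfrac12\#(\lambda\cap I)+Ck^{1/7}n^{1-1/(7d)} .
\end{equation}
Here we may take $t=1$, and we may assume that $1\le k\le\ell=n^{1/d}$. Let $K=\lceil k^{6/7}\ell^{1/7}\rceil$ and let $S$ be as in Lemma~\ref{lem:layers}. The ideal $\lambda\setminus S$ has at most $kn/K$ boxes in $I$. By Lemma~\ref{lem:mono}(b),
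\[
 \E\#(\lambda[1/2]\cap I)\le kn/K+\E Z,\qquad Z=\#(S[1/2]\cap I).
\]
The uniform distribution on $\cO(S,1)$ is the uniform distribution on $\prod_j\cO(S_j,1)$, conditioned on an event of probability $q\ge\exp(-Cn(K/\ell)^{1/3})$. Without the conditioning, $Z$ is binomial with parameters $\#(S\cap I)\le n$ and $1/2$. By Jensen's inequality, for all $\theta>0$,
\[
 \exp\bigl(\theta(\E Z-\tfrac12\#(S\cap I))\bigr)\le q^{-1}e^{n\theta^2/8}.
\]
Optimizing over $\theta$ gives $\E Z\le\frac12\#(S\cap I)+Cn(K/\ell)^{1/6}$, and \eqref{eq:half} follows from the choice of $K$.

Now let $t\ge\#\lambda$ and, for any ideal $I$, put
\[
 D_I(s)=s^{-1}\E\#(\lambda[s]\cap I)-t^{-1}\#(\lambda\cap I).
\]
By Lemma~\ref{lem:mono}(a), applied conditionally on the diagram at an intermediate time, $D_I$ is decreasing, with $D_I(t)=0$. For a slab of thickness at most $k$, in any direction, we apply \eqref{eq:half} to $\lambda[s]$. Since $\E\#\lambda[s]\le s$, concavity gives
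\[
 D_I(s/2)-D_I(s)\le Ck^{1/7}s^{-1/(7d)} .
\]
Summing over the times $t,t/2,t/4,\ldots$ we obtain $D_I(s)\le Ck^{1/7}s^{-1/(7d)}$. Finally, $D_{I\cup I'}=D_I+D_{I'}-D_{I\cap I'}\le D_I+D_{I'}$. The complement $I$ of $z+\bV$ is a union of $d$ such slabs, and the expression in the lemma equals $sD_I(s)$.
\end{proof}

It is convenient to allow measures $\alpha$ on $\bar\bV$ with total mass $a\in(0,1]$. Suppose that $\#\lambda^n\le t_n\to\infty$, that
\begin{equation}\label{eq:alphaseq}
 \frac1{t_n}\sum_{x\in\lambda^n}\delta_x\ \to\ \alpha\quad\text{weakly},
\end{equation}
and that $(\lambda^n)$ converges to the distribution of a central chain $X$. Let $N$ be an independent Poisson process with rate $a$. We call $Y(t)=X_{N(t)}$, $t\ge0$, an \emph{$\alpha$-process}. With horizon $t_n$, the diagrams $\lambda^n[t]$ converge in distribution to $Y(t)$, and their sizes are uniformly integrable. Given $Y(t)$, the entrance times of its boxes are uniform on $\cO(Y(t),t)$.

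\begin{lemma}\label{lem:freq}
Let $Y$ be an $\alpha$-process and let $z\in\bV$ have all coordinates at most $k$. Then $\#(Y(t)\cap(z+\bV))$ is stochastically smaller than a Poisson variable with mean $t\alpha(\{x\ge z\})$, and its mean falls short of this value by at most $Ck^{1/7}t^{1-1/(7d)}$. In particular, $t^{-1}\sum_{x\in Y(t)}\delta_x\to\alpha$ in probability.
\end{lemma}

\begin{proof}
Let $n\to\infty$ in Lemmas~\ref{lem:mono}(b) and~\ref{lem:leak}. For fixed $z$, the count can thus be coupled with the Poisson variable so that the two differ by $o(t)$ in $L^1$.
\end{proof}

\section{Limit shapes}\label{sec:shape}

We now show that $\alpha$ determines the shape of an $\alpha$-process. The shape is defined through the number of ways of growing with a given slope. For $p\in[0,\infty)^d$, $\eps>0$ and $L\in\bN$, let $T(p,\eps,L)$ be the set of increasing functions $g:\{0,\ldots,L-1\}^d\to\bR$ with $|g(x)-p\cdot x|\le\eps L$ for all $x$. Put
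\[
 v(p,\eps,L)=\bigl(\vol T(p,\eps,L)\bigr)^{1/L^d},\qquad
 \sigma(p)=\lim_{\eps\downarrow0}\,\limsup_{L\to\infty}\,v(p,\eps,L).
\]
We will use the Brunn-Minkowski inequality: $\vol(A+B)^{1/m}\ge\vol(A)^{1/m}+\vol(B)^{1/m}$ for nonempty compact sets $A,B\subset\bR^m$.

\begin{lemma}\label{lem:sigma}
\emph{(a)} $\min_ip_i\le\sigma(p)\le e\min_ip_i$.

\emph{(b)} If all $p_i$ are positive, then $\liminf_{M\to\infty}v(p,\eps',M)\ge\sigma(p)$ for every $\eps'>0$.

\emph{(c)} The function $\sigma$ is homogeneous of degree one, concave and continuous.
\end{lemma}

\begin{proof}
(a) Let $p_*=\min_ip_i$. All functions with $0\le g(x)-p\cdot x\le p_*$ are increasing, which gives the lower bound. On a line in direction $i$, an element of $T(p,\eps,L)$ is an increasing sequence in a fixed interval of length $(p_i+2\eps)L$. Such sequences have volume $((p_i+2\eps)L)^L/L!\le(e(p_i+2\eps))^L$.

(b) In a cube of side $M$, place a regular array of cubes of side $L$, separated by corridors of width $w=\lceil2\eps L/p_*\rceil$. On each small cube choose an increasing function within $\eps L$ of $p\cdot x$. By the choice of $w$, these combine to an increasing function $g$ on the union of the small cubes. Then
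\[
 \bar g(x)=\max\bigl(\{p\cdot x-\eps L\}\cup\{g(y):\,y\le x\}\bigr)
\]
is an increasing extension to the large cube, still within $\eps L$ of $p\cdot x$. Let $\delta=\eps'/(2d)$. Choose $U(x)\in[0,1]$ arbitrarily off the small cubes and put $U(x)=0$ on them. For large $M$ the function $\bar g(x)+\delta(|x|+U(x))$ belongs to $T(p,\eps',M)$. By Fubini's theorem,
\[
 \liminf_{M\to\infty}v(p,\eps',M)\ge v(p,\eps,L)^\theta\,\delta^{1-\theta},\qquad\theta=\bigl(L/(L+w)\bigr)^d .
\]
Now take the upper limit in $L$ and let $\eps\downarrow0$.

(c) Homogeneity follows by scaling. Since $T(p,\eps,L)+T(q,\eps,L)\subset T(p+q,2\eps,L)$, the Brunn-Minkowski inequality and (b) give $\sigma(p+q)\ge\sigma(p)+\sigma(q)$ in the open orthant. So $\sigma$ is concave and continuous there, and (a) extends both properties to the boundary.
\end{proof}

For $y\in[0,\infty)^d$ let
\[
 \sigma^\circ(y)=\inf_{p\in(0,\infty)^d}\frac{y\cdot p}{\sigma(p)},\qquad
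 W(y)=\vol(\{\sigma^\circ\le1\})\,\sigma^\circ(y)^d,\qquad \Omega_d=\{W\le1\}.
\]
The function $\sigma^\circ$ is increasing, homogeneous, concave and continuous, with $|y|/e\le\sigma^\circ(y)\le|y|$. Hence $\vol\{W\le w\}=w$, and $\Omega_d$ is a bounded, downward closed set of volume one whose complement in the orthant is convex. Superadditivity gives
\begin{equation}\label{eq:strict}
 \sigma^\circ(y')-\sigma^\circ(y)\ge|y'-y|/e\quad\text{if }y\le y'.
\end{equation}

Let $y\in(0,\infty)^d$ be a point where $\sigma^\circ$ is differentiable; almost all points are of this kind. By Lemma~\ref{lem:sigma} the infimum defining $\sigma^\circ(y)$ is attained. A minimizer $p$ with $\sigma(p)=1$ is a supergradient of $\sigma^\circ$ at $y$ and thus equals $\nabla\sigma^\circ(y)$. It follows that $\sigma(\nabla W(y))=dW(y)/\sigma^\circ(y)$ and that, for all $p\in[0,\infty)^d$,
\begin{equation}\label{eq:calib}
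 \sigma(p)\ \le\ \frac{y\cdot p}{d\,W(y)}\;\sigma(\nabla W(y)),
\end{equation}
with equality only if $p$ is a multiple of $\nabla W(y)$. This equality statement is what allows us to do without strict concavity of $\sigma$.

Put $\Omega_1=[0,1]$. For $z\in\bar\bV\setminus\bV$ let $D(z)=\{i:\,z_i=\infty\}$ and let
\[
 \bV_z=\{x\in\bV:\ x_i=z_i\text{ for all }i\notin D(z)\},
\]
a copy of $\bN_0^k$ with $k=\#D(z)$. We place a discrete version of $\Omega_k$ in $\bV_z$ and take the union:
\[
 \Lambda_z(s)=\bigl\{x\in\bV_z:\ (x_i+1)_{i\in D(z)}\in s^{1/k}\Omega_k\bigr\},\qquad
 \Lambda(\alpha,t)=\bigcup_{z\in\bar\bV\setminus\bV}\Lambda_z\bigl(\alpha(z)t\bigr).
\]
Clearly $\#\Lambda_z(s)\le s$ and $\#\Lambda_z(s)/s\to1$. For any neighbourhood of $z$, all but $o(s)$ points of $\Lambda_z(s)$ lie in it. Therefore, for every finite measure $\alpha$ on $\bar\bV\setminus\bV$,
\begin{equation}\label{eq:Lambda}
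 \frac1t\sum_{x\in\Lambda(\alpha,t)}\delta_x\ \to\ \alpha\quad\text{weakly as }t\to\infty .
\end{equation}

\begin{theorem}\label{thm:shape}
Every $\alpha$-process $Y$ satisfies $\ \E\#\bigl(Y(t)\bigtriangleup\Lambda(\alpha,t)\bigr)=o(t)$ as $t\to\infty$.
\end{theorem}

In particular, the diagram $X_n$ of the Plancherel process, scaled by $n^{-1/d}$, converges to $\Omega_d$.

We need three lemmas, all concerning the bulk. Fix an $\alpha$-process $Y$ with $\gamma:=\alpha(\boldsymbol\infty)>0$, and let $f(x)\in(0,\infty]$ be the time at which $x$ enters $Y$. For real $\ell\ge1$ the \emph{profile} at scale $\ell$ is
\[
 f_\ell(y)=\ell^{-d}f(\lfloor\ell y\rfloor),\qquad y\in(0,\infty)^d .
\]
It is a random element of the space $\cU$ of increasing functions $u:(0,\infty)^d\to[0,\infty]$, taken modulo null sets, with the topology of local convergence in measure of $e^{-u}$. By Helly's selection argument $\cU$ is compact, and convergence in $\cU$ is the same as convergence at all continuity points of the limit. A finite increasing function on an open subset of $\bR^d$ is differentiable almost everywhere \citep{CC87}. Since the boundary of a downward closed set is a null set, each $u\in\cU$ is differentiable at almost all points of $\{u<\infty\}$.

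Let $\cL$ be the set of limit points of the distributions of $f_\ell$ as $\ell\to\infty$. It is compact, and it is invariant under the maps $u\mapsto r^{-d}u(r\,\cdot)$, $r>0$.

\begin{lemma}\label{lem:mass}
If $\mu\in\cL$, then $\mu$-almost every $u$ satisfies
\begin{equation}\label{eq:mass}
 \vol\{u\le s\}=\gamma s\quad\text{for all }s>0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $s,\eps>0$ and let $Z_\ell=\vol(\{f_\ell\le s\}\cap[\eps,\infty)^d)$. We apply Lemma~\ref{lem:freq} with $t=s\ell^d$ and $z=(k,\ldots,k)$, where $k=\lfloor\eps\ell\rfloor$ or $\lceil\eps\ell\rceil$. As $\alpha(\{x\ge z\})\to\gamma$, we get $(Z_\ell-\gamma s)_+\to0$ in probability and
\[
 \liminf_{\ell\to\infty}\E Z_\ell\ge\gamma s-C\eps^{1/7}s^{1-1/(7d)} .
\]
The map $u\mapsto\vol(\{u<s\}\cap[\eps,\infty)^d)$ is lower semicontinuous, so the first statement shows that $\vol\{u\le s\}\le\gamma s$ for all $s$, $\mu$-almost surely.

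The volume of $\{f_\ell\le s\}$ is $\ell^{-d}N(s\ell^d)$, which is uniformly integrable and at most $2s$ with probability tending to one. In that case the set that defines $Z_\ell$ lies in the cube $[\eps,2s\eps^{1-d}]^d$. The volume of the part of $\{u\le s\}$ in this cube is bounded and upper semicontinuous in $u$. Letting $\ell\to\infty$ and then $\eps\downarrow0$, we see that the $\mu$-mean of $\vol\{u\le s\}$ is at least $\gamma s$. This proves \eqref{eq:mass} for rational $s$, and hence for all $s$.
\end{proof}

Next we use the fact that the entrance times fill their polytope uniformly: no deformation within the polytope can increase the volume of a likely set by much. We deform in the direction of $W$. Let $\phi(\rho)=(2-\rho)_+^3$, let $\eta\ge0$ be a smooth function with compact support in $(0,\infty)$, and put
\[
 \Psi(s,w)=\eta(s)\,\phi'(w/s),
\]
with the value $0$ for $s\in\{0,\infty\}$. Subscripts $s$ and $w$ denote partial derivatives; note that $\Psi_w\ge0$. In integrals with respect to $y$, functions of $(s,w)$ are evaluated at $(u(y),W(y))$.

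\begin{lemma}\label{lem:var}
Let $u$ belong to the support of some $\mu\in\cL$, and let $R=\sigma(\nabla W)/\sigma(\nabla u)\in(0,\infty]$. Then, with $0\cdot\infty=0$,
\begin{equation}\label{eq:var}
 \int\bigl(\Psi_s+\Psi_wR\bigr)\,dy\ \le\ 0 .
\end{equation}
\end{lemma}

\begin{proof}
Let the support of $\eta$ be contained in $(0,b)$. Then $\Psi=0$ for $w\ge2b$. For small $\eps>0$ the function $\Phi(s,w)=s+\eps\Psi(s,w)$ satisfies $\Phi_s\ge1/2$ and $\Phi_w\ge0$ on $[0,b]\times[-1,\infty)$, and it maps this set into $[0,b]$. We show that for every $M\in(0,\infty)$,
\begin{equation}\label{eq:log}
 \int\log\bigl(\Phi_s+\Phi_w\min(R,M)\bigr)\,dy\ \le\ 0 .
\end{equation}
Dividing by $\eps$, and letting first $\eps\downarrow0$ and then $M\to\infty$, gives \eqref{eq:var}.

\smallbreak
\emph{Step 1: cubes on which everything is nearly affine.} Fix $0<\delta<1/4$ and put
\[
 A=(1-\delta)\min(R,M),\qquad \xi=\log(\Phi_s+\Phi_wA).
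\]
The function $\xi$ is bounded uniformly in $\delta$ and vanishes outside $\{W<2b\}$. By \eqref{eq:strict} there is a $c=c(\delta)\in(0,1]$ such that $W(y')-W(y)\ge c|y'-y|$ whenever $y\le y'$ and $W(y)\ge\delta$.

Let $G$ be the set of Lebesgue points $y$ of $\xi$ at which $u$ and $W$ are differentiable, $W>\delta$ and $\Phi_w>0$. For $y\in G$ all coordinates of $\nabla W(y)$ are positive and $A(y)<R(y)$. By the definition of $\sigma$ and Lemma~\ref{lem:sigma}(b) there is an $\eps_y>0$ with
\begin{equation}\label{eq:ratio}
 v\bigl(\nabla W(y),c\delta/8,L\bigr)\ \ge\ A(y)\,v\bigl(\nabla u(y),\eps_y,L\bigr)\quad\text{for all large }L .
\end{equation}
Let $Q$ be a closed axis-parallel cube with centre $y$ and side $r\le\delta$, and put $\beta_Q=c\delta r/2$. Let $\bar u_Q$ and $\bar W_Q$ be the first-order Taylor polynomials of $u$ and $W$ at $y$. Let $\bar\Phi_Q$ be that of $\Phi$ at $(u(y),W(y))$, and denote its coefficients of $s$ and $w$ by $a_Q>0$ and $b_Q>0$. For all sufficiently small $r$ the following hold.
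\begin{itemize}
\item[(i)] We have $W>\delta$ on $Q$, and the mean of $\xi$ over $Q$ is within $\delta$ of $\xi(y)$.
\item[(ii)] On $Q$ we have $|u-\bar u_Q|\le\eps_yr/4$, $\ \bar u_Q+\eps_yr<b$, and $|W-\bar W_Q|\le\beta_Q/4$.
\item[(iii)] We have $|\Phi(s,w)-\bar\Phi_Q(s,w)|\le b_Q\beta_Q/2$ whenever $|s-\bar u_Q(y')|\le\eps_yr$ and $|w-W(y')|\le\beta_Q$ for some $y'\in Q$.
\end{itemize}
By Vitali's covering theorem, finitely many disjoint cubes of this kind cover $G$ up to a set of volume at most $\delta$. We fix such a family and write $y_Q$ for the centres.

For large $\ell$ and a cube $Q$ of side $r$, choose a lattice cube $B_Q\subset\bV$ with $L_Q=\lfloor(1-\delta)r\ell\rfloor$ points per side, such that $B_Q/\ell$ lies in the cube with centre $y_Q$ and side $(1-\delta)r$. The margins and the choice of $c$ ensure that
\begin{equation}\label{eq:sep}
 W(x/\ell)+\beta_Q\le W(x'/\ell)-\beta_{Q'}\quad\text{if }x\in B_Q,\ x'\in B_{Q'},\ x\le x',\ Q\ne Q'.
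\end{equation}
For $x\in\bV$ outside the lattice cubes let $w_0(x)$ be the largest of the number $W(x/\ell)-\delta$ and the numbers $W(x'/\ell)+\beta_Q$ with $x'\in B_Q$ and $x'\le x$. Then $w_0$ is increasing and $|w_0(x)-W(x/\ell)|\le\delta$. For such $x$ and for $x'\in B_Q$,
\begin{equation}\label{eq:w0}
 x'\le x\ \Rightarrow\ W(x'/\ell)+\beta_Q\le w_0(x),\qquad
 x\le x'\ \Rightarrow\ w_0(x)\le W(x'/\ell)-\beta_Q .
\end{equation}
The second implication follows from \eqref{eq:sep} and $\beta_Q\le\delta$, because a point outside $B_Q$ cannot lie between two points of $B_Q$.

\smallbreak
\emph{Step 2: a likely set of entrance times.} As $u$ is in the support of $\mu$, there are a sequence $\ell\to\infty$ and neighbourhoods shrinking to $u$ that contain $f_\ell$ with probability at least $1/\ell$. Conditioning on $Y(b\ell^d)$ and dividing times by $\ell^d$, we obtain diagrams $\lambda=\lambda_\ell$ and compact sets $E=E_\ell\subset\cO(\lambda,b)$ with
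\begin{equation}\label{eq:likely}
 \vol E\ \ge\ \vol\cO(\lambda,b)/(2\ell).
\end{equation}
Moreover, if $h\in E$ is extended by the value $b$ outside $\lambda$, then $h(\lfloor\ell\,\cdot\rfloor)$ tends to $\min(u,b)$ in $\cU$, uniformly over $h\in E$.

Every point of $B_Q/\ell$ lies between two nearby points from a fixed finite set of continuity points of $u$ in $Q$. By monotonicity and (ii), for large $\ell$ we thus have $B_Q\subset\lambda$ and
\begin{equation}\label{eq:tube}
 |h(x)-\bar u_Q(x/\ell)|\le\eps_{y_Q}L_Q/\ell\quad\text{for all }h\in E,\ x\in B_Q .
\end{equation}

\smallbreak
\emph{Step 3: the deformation.} Let $\cG_Q$ be the set of increasing functions $g$ on $B_Q$ with $|g(x)-\bar W_Q(x/\ell)|\le(c\delta/8)L_Q/\ell$. By (ii), these satisfy $|g(x)-W(x/\ell)|\le\beta_Q/2$. Given $h\in E$ and functions $g_Q\in\cG_Q$, define $F$ on $\lambda$ by
\[
 F(x)=\begin{cases}\bar\Phi_Q\bigl(h(x),g_Q(x)\bigr),& x\in B_Q,\\[1mm]
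 \Phi\bigl(h(x),w_0(x)\bigr),& x\text{ outside the lattice cubes}.\end{cases}
\]
By (iii) and \eqref{eq:tube}, for $x\in B_Q$,
\[
 \Phi\bigl(h(x),W(x/\ell)-\beta_Q\bigr)\ \le\ F(x)\ \le\ \Phi\bigl(h(x),W(x/\ell)+\beta_Q\bigr).
\]
So $F$ has values in $[0,b]$. It is increasing within each $B_Q$ because $a_Q,b_Q>0$. For all other pairs $x\le x'$, the inequality $F(x)\le F(x')$ follows from the last display, \eqref{eq:sep}, \eqref{eq:w0} and the monotonicity of $\Phi$, $h$ and $w_0$. Hence the set $E'$ of all these functions $F$ is contained in $\cO(\lambda,b)$.

\smallbreak
\emph{Step 4: comparison of volumes.} We pass from $E$ to $E'$ in stages. First we transform the coordinates outside the lattice cubes. This map is injective, with Jacobian $\prod_x\Phi_s(h(x),w_0(x))$. Only $O(\ell^d)$ of the factors differ from one. Uniformly on $E$, the logarithm of the Jacobian is
\[
 \ell^d\Bigl(\int_{(\bigcup Q)^c}\log\Phi_s\,dy+o(1)\Bigr),
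\]
where from now on $o(1)$ refers to letting $\ell\to\infty$ and then $\delta\downarrow0$.

Then we treat the cubes one after the other. Let $m=L_Q^d$ and fix all coordinates outside $B_Q$. A nonempty fibre $H\subset\bR^{B_Q}$ of the current set is replaced by a translate of $a_QH+b_Q\cG_Q$. The coordinates in $B_Q$ have not been changed so far, so the elements of $H$ are increasing and satisfy \eqref{eq:tube}. By \eqref{eq:ratio} we therefore have $\vol(\cG_Q)^{1/m}\ge A(y_Q)\vol(H)^{1/m}$, and the Brunn-Minkowski inequality gives
\[
 \vol(a_QH+b_Q\cG_Q)\ \ge\ \bigl(a_Q+b_QA(y_Q)\bigr)^m\vol H\ =\ e^{m\xi(y_Q)}\vol H .
\]
By Fubini's theorem the volume of the whole set is multiplied by at least the same factor. On the other hand, $\vol E'\le2\ell\vol E$ by \eqref{eq:likely}. Taking logarithms and using (i), we arrive at
\[
 \int_{(\bigcup Q)^c}\log\Phi_s\,dy+\int_{\bigcup Q}\xi\,dy\ \le\ o(1).
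\]
Outside the cubes, $\xi=\log\Phi_s$ except on a set of volume at most $2\delta$. Letting $\delta\downarrow0$ proves \eqref{eq:log}.
\end{proof}

The inequality \eqref{eq:var} provides a monotone quantity. We use polar coordinates $y=w^{1/d}\theta$, with $w=W(y)$ and $\theta\in(0,\infty)^d$, $W(\theta)=1$. Then $dy=dw\,\nu(d\theta)$ for a probability measure $\nu$. For $u\in\cU$ and $s>0$ put
\[
 w_\theta(s)=\sup\{w:\ u(w^{1/d}\theta)\le s\},\qquad
 m_u(s)=\int s\,\phi\bigl(w_\theta(s)/s\bigr)\,\nu(d\theta),
\]
where $\sup\emptyset=0$. Equivalently,
\begin{equation}\label{eq:mu}
 m_u(s)=s\phi(0)+\int_{\{u\le s\}}\phi'\bigl(W(y)/s\bigr)\,dy .
\end{equation}

\begin{lemma}\label{lem:rigid}
Suppose that $u\in\cU$ satisfies \eqref{eq:mass}, and \eqref{eq:var} for all $\eta$.

\emph{(a)} The function $s\mapsto m_u(s)/s$ is increasing.

\emph{(b)} If this function is constant on $[1,\infty)$, then its value there is $\phi(\gamma)$.
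\end{lemma}

\begin{proof}
(a) The set $\{u\le s\}$ is downward closed and has positive finite volume. Hence $0<w_\theta(s)<\infty$ for all $\theta$, and $\int w_\theta(s)\,\nu(d\theta)=\gamma s$. Since $s\phi(w/s)$ is a Lipschitz function on $(0,\infty)^2$, it follows that $m_u$ is continuous. Also, $m_u(0+)=0$.

Let $\rho=w/s$, and let $u'=y\cdot\nabla u/(dW)$ be the derivative of $u$ with respect to $w$ along a ray. By \eqref{eq:calib}, almost everywhere on $\{\Psi_w>0\}$,
\begin{equation}\label{eq:chain}
 R\ \ge\ 1/u'\ \ge\ 2\rho-\rho^2u' .
\end{equation}
By \eqref{eq:var}, $R$ is finite almost everywhere on this set. Equality on the left forces $\nabla u$ to be a multiple of $\nabla W$, and equality on the right means that $\rho u'=1$.

Let $\Gamma_\theta$ be the graph of $w_\theta$ in the $(s,w)$-plane, with the jumps filled in. This is an increasing curve, hence locally rectifiable. On it $ds\ge u'\,dw$ as measures, since $u'\,dw$ is the absolutely continuous part of $ds$ with respect to $dw$. From \eqref{eq:var} and \eqref{eq:chain} we obtain
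\begin{equation}\label{eq:form}
 0\ \ge\ \int(\Psi_s+\Psi_wR)\,dy\ \ge\ \int\nu(d\theta)\int_{\Gamma_\theta}\bigl((\Psi_s+2\rho\Psi_w)\,dw-\rho^2\Psi_w\,ds\bigr).
\end{equation}
With $d\rho=(dw-\rho\,ds)/s$, the differential form on the right equals
\[
 \eta'(s)\phi'(\rho)\,dw+\eta(s)\rho\phi''(\rho)\,d\rho
 \ =\ d\Bigl[\eta(s)\bigl(\rho\phi'(\rho)-\phi(\rho)\bigr)+\eta'(s)\,s\phi(\rho)\Bigr]-\eta''(s)\,s\phi(\rho)\,ds .
\]
The exact part integrates to zero because $\eta$ has compact support. So the right-hand side of \eqref{eq:form} is $-\int\eta''(s)m_u(s)\,ds$. As $\eta\ge0$ was arbitrary, $m_u$ is convex, and (a) follows from $m_u(0+)=0$.

\smallbreak
(b) If $\eta$ is supported in $(1,\infty)$, the right-hand side of \eqref{eq:form} now vanishes, so all inequalities used in its derivation are equalities. Note that $\Psi_w>0$ wherever $\eta(s)>0$ and $\rho<2$. Using countably many $\eta$ we reach two conclusions. First, $\nabla u$ is a multiple of $\nabla W$ almost everywhere on $\{1<u<\infty,\ W<2u\}$. Secondly, for $\nu$-almost all $\theta$ we have $\rho\,ds=\rho u'\,dw=dw$, that is $d\rho=0$, on the part of $\Gamma_\theta$ where $s>1$ and $\rho<2$. For these $\theta$, the function $\min(\rho,2)$ is therefore constant on $\Gamma_\theta\cap\{s>1\}$, with value
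\[
 r(\theta)=\min\bigl(w_\theta(2)/2,\,2\bigr).
\]

Extend $r$ to a function on $(0,\infty)^d$ that is constant along rays. The gauge $j(y)=\inf\{t>0:\,u(y/t)\le2\}$ is positive, increasing and homogeneous, so it is locally Lipschitz on the open orthant. The same is then true of $r=\min(W/(2j^d),2)$. On the open set $\{r<2,\ W>r\}$ we have $u=W/r$ almost everywhere. By the first conclusion, $\nabla r$ is a multiple of $\nabla W$ almost everywhere on this set. But $y\cdot\nabla r=0$ and $y\cdot\nabla W>0$, so $\nabla r=0$ there. By homogeneity $\nabla r=0$ almost everywhere on $\{r<2\}$, and this also holds on the level set $\{r=2\}$. Hence $r$ is constant. The $\nu$-mean of $w_\theta(2)/2$ is $\gamma\le1$, so $w_\theta(2)=2\gamma$ for all $\theta$, and $m_u(2)/2=\phi(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
We show that for each $z$ with $\alpha(z)>0$,
\begin{equation}\label{eq:incl}
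 \E\#\bigl(\Lambda_z(\alpha(z)t)\setminus Y(t)\bigr)=o(t).
\end{equation}
Since $\#\Lambda_z(\alpha(z)t)\le\alpha(z)t$, dominated convergence then gives $\E\#(\Lambda(\alpha,t)\setminus Y(t))=o(t)$. By \eqref{eq:alphaseq} we have $\alpha(\bV)=0$, so \eqref{eq:Lambda} shows that $\#\Lambda(\alpha,t)=\E\#Y(t)+o(t)$. Together these prove the theorem.

We begin with $z=\boldsymbol\infty$. For each $\mu\in\cL$, Lemma~\ref{lem:rigid} applies to $\mu$-almost all $u$, by Lemmas~\ref{lem:mass} and~\ref{lem:var}. By \eqref{eq:mu}, the map $u\mapsto m_u(1)$ is bounded, and it is continuous at every $u$ that satisfies \eqref{eq:mass}. So $\int m_u(1)\,\mu(du)$ attains its maximum over $\cL$, say at $\mu^*$.

The map $u\mapsto s^{-1}u(s^{1/d}\,\cdot)$ preserves $\cL$ and replaces $m_u(1)$ by $m_u(s)/s$. Hence the $\mu^*$-mean of $m_u(s)/s$ is at most that of $m_u(1)$. By Lemma~\ref{lem:rigid}(a), $m_u(s)/s$ is then constant on $[1,\infty)$ for $\mu^*$-almost all $u$. By part (b), the maximum equals $\phi(\gamma)$.

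On the other hand, \eqref{eq:mass} and Jensen's inequality give $m_u(1)\ge\phi(\gamma)$, with equality only if $w_\theta(1)=\gamma$ for $\nu$-almost all $\theta$. Thus, for every $\mu\in\cL$ and $\mu$-almost all $u$, the sets $\{u\le1\}$ and $\{W\le\gamma\}$ agree up to a null set, and $\{u=1\}$ is a null set. Consequently $\vol(\{W\le\gamma\}\setminus\{f_\ell\le1\})\to0$ in probability. With $t=\ell^d$ this gives \eqref{eq:incl} for $z=\boldsymbol\infty$, in every dimension $d\ge2$. In dimension one the corresponding statement is the law of large numbers for the Poisson process.

Now let $z$ be arbitrary with $\alpha(z)>0$, and let $\lambda^n$ and $t_n$ be as in \eqref{eq:alphaseq}. We have $\bV_z=I\cap(z'+\bV)$, where $I$ is the ideal $\{x\in\bV:\,x\le z\}$ and $z'$ is obtained from $z$ by replacing the infinite coordinates by zero. Put $\kappa^n=\lambda^n\cap I$. By Lemma~\ref{lem:mono} there is a coupling, with horizon $t_n$, in which
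\[
 \lambda^n[t]\ \supset\ \kappa^n[t]\cap\bV_z\ \subset\ (\lambda^n\cap\bV_z)[t].
\]
By Lemma~\ref{lem:leak}, applied to $\kappa^n$ and $z'$, the expected sizes of the last two sets differ by $O(t^{1-1/(7d)})$, uniformly in $n$. The sets $\lambda^n\cap\bV_z$ are diagrams of dimension $\#D(z)$. They satisfy \eqref{eq:alphaseq} with $\alpha$ replaced by its restriction $\alpha'$ to the closure of $\bV_z$, which is open and closed in $\bar\bV$ and has $z$ as its top point. Along a subsequence they define an $\alpha'$-process $Y'$. Letting $n\to\infty$ we obtain
\[
 \E\#\bigl(\Lambda_z(\alpha(z)t)\setminus Y(t)\bigr)\le\E\#\bigl(\Lambda_z(\alpha(z)t)\setminus Y'(t)\bigr)+o(t).
\]
The right-hand side is $o(t)$ by the case already treated, in dimension $\#D(z)$.
\end{proof}

It remains to go from the shape back to the chain.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y$ and $Y'$ be $\alpha$-processes for the same probability measure $\alpha$, and let $s<t$. Take $Y(t)$ and $Y'(t)$ independent and put $\kappa=Y(t)\cap Y'(t)$. Given these diagrams, Lemma~\ref{lem:mono}(a) allows us to couple the earlier states so that both $Y(s)$ and $Y'(s)$ contain $\kappa[s]$. Comparing expected sizes, we get
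\[
 P\bigl(Y(s)\ne Y'(s)\bigr)\ \le\ \frac st\,\E\#\bigl(Y(t)\bigtriangleup Y'(t)\bigr).
\]
By Theorem~\ref{thm:shape} this tends to zero as $t\to\infty$. So $Y(s)$ and $Y'(s)$ have the same distribution. Conditioning on the size shows that the two central chains have the same one-dimensional marginals, and hence the same distribution. We call it $P_\alpha$. By Lemma~\ref{lem:freq}, different measures $\alpha$ give different $P_\alpha$.

(a) If $\pi(\lambda^n)\to\alpha$, then every Doob-Martin limit point of $(\lambda^n)$ equals $P_\alpha$, so the sequence converges. Conversely, if $(\lambda^n)$ converges, then all weak limit points $\alpha$ of $\pi(\lambda^n)$ have the same $P_\alpha$ and thus coincide.

Every such limit belongs to $\Theta_d$. Indeed, it gives no mass to the points of $\bV$. For $z\notin\bV$ let $U_k(z)$ be the set of $x\in\bar\bV$ with $x_j=z_j$ for $j\notin D(z)$ and $x_j\ge k$ for $j\in D(z)$. These sets are open and closed, and they decrease to $\{z\}$. If $z_i<\infty$, a diagram has at least as many boxes in $U_k(z)$ as in $U_k(z+e_i)$, so $\alpha(z+e_i)\le\alpha(z)$. Conversely, for $\alpha\in\Theta_d$ the sets $\Lambda(\alpha,n)$ are diagrams, and $\pi(\Lambda(\alpha,n))\to\alpha$ by \eqref{eq:Lambda}. Thus $\Theta_d$ is the set of all limits, and in particular it is compact.

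If $\alpha_n\to\alpha$ in $\Theta_d$, choose diagrams $\lambda^n$ with at least $n$ boxes such that, in fixed metrics, $\pi(\lambda^n)$ is within $1/n$ of $\alpha_n$ and $\lambda^n$ is within $1/n$ of $P_{\alpha_n}$. Then $\pi(\lambda^n)\to\alpha$, so $\lambda^n\to P_\alpha$ and $P_{\alpha_n}\to P_\alpha$. The bijection $\alpha\mapsto P_\alpha$ is therefore continuous, hence a homeomorphism.

(c) By Section~\ref{sec:summ} and part (a), $\pi(X_n)$ converges almost surely to some $\alpha_\infty$, and $X_\infty=P_{\alpha_\infty}$ is the conditional distribution of $X$ given $\cT(X)$. Now use \eqref{eq:tail}.

(b) Under $P_\alpha$, Lemma~\ref{lem:freq} shows that $\alpha_\infty=\alpha$ almost surely. By (c), the tail $\sigma$-field is trivial.
\end{proof}

\section{Comments and related work}\label{sec:compl}

We indicate the origins of the tools used above and mention some remaining questions.

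\smallbreak
{\bf (a)} Central chains on a general partially ordered set have been studied by \citet{BL12} under the name of order-invariant measures. For trees as states see \citet{EGW12} and, for a recent result on Hoffman's graph of rooted trees, \citet{Zha26}. The comparison of two central chains by a coupling that runs backwards from a late time is in the spirit of the intrinsic metric of \citet{Ver14}.

\smallbreak
{\bf (b)} For $d=2$, \citet{BG15} derive Thoma's theorem from a monotonicity property with respect to the dominance order, together with a law of large numbers for explicitly known measures. Our argument uses inclusion of diagrams and needs no explicit measures. In particular, it gives a proof of the two-dimensional classification without characters, symmetric functions or hook lengths. By Theorem~\ref{thm:shape}, $\Omega_2$ is the region found by \citet{LS77} and \citet{VK77}.

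\smallbreak
{\bf (c)} The use of the FKG inequality for linear extensions, as in Lemma~\ref{lem:mono}, is classical; see \citet{She82} and \citet{Fis84}. The Brunn-Minkowski inequality was applied to order polytopes by \citet{KL91}. The function $-\log\sigma$ is a surface tension in the sense of \citet{CKP01} and \citet{Shef05}, and the sorting in Lemma~\ref{lem:layers} is a relative of Sheffield's cluster swapping. A variational principle for two-dimensional tableaux is due to \citet{Sun18}. The passage from $\sigma$ to $\Omega_d$ is the maximizing version of the Wulff construction, which \citet{Shl01} introduced for problems about Young diagrams.

\smallbreak
{\bf (d)} For $d\ge3$ we have no closed form for $\sigma$, for $\Omega_d$, or for the transition probabilities of the Plancherel process, and the compactness argument in Section~\ref{sec:shape} gives no rate of convergence. It would also be interesting to know for which background sets the proportions of occupied sites above the individual points account for all persisting randomness. Products of trees would be a natural class to consider, as they include both search trees and Young diagrams.

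\end{document}
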